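\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\newcommand{\R}{{\mathbb R}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\zcal}{\mathcal{Z}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Area}{Area}

\begin{document}
\title[A power lower bound]{A power lower bound on the number of nodal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a negatively curved surface with a reflection symmetry, almost every member of an orthonormal basis of even or odd eigenfunctions has at least $c\lambda^{1/4}$ nodal domains, where $\lambda$ is the eigenvalue. The previous bound, due to Zelditch, was a small power of $\log\lambda$. The new bound holds along every quantum ergodic sequence. It therefore applies to each Hecke--Maass cusp form on the modular surface, where it improves Zenz's bound $\lambda^{1/12-\epsilon}$ for the nodal domains meeting a fixed segment of the symmetry axis. We also prove a power saving estimate for the number of eigenfunctions with few nodal domains.
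\end{abstract}
\maketitle

\section{Introduction}

Ghosh--Reznikov--Sarnak \cite{GRS,GRS2} observed that on a surface with a reflection, nodal domains can be produced from sign changes along the fixed curve. Assuming a Lindel\"of hypothesis, they found $\lambda^{1/24-\epsilon}$ nodal domains of an even Hecke--Maass form meeting a compact part of the modular surface. Jung \cite{Ju} obtained $\lambda^{1/16-\epsilon}$ unconditionally for almost all such forms, and Zenz \cite{Zen} recently obtained $\lambda^{1/12-\epsilon}$ for all of them. Much less is known without arithmetic. Jung--Zelditch \cite{JZ} proved that in negative curvature the number of nodal domains tends to infinity along a density one subsequence, and Jang--Jung \cite{JJ} proved the same along every quantum ergodic sequence. Zelditch \cite{Z2} gave the rate $(\log\lambda)^K$, $K<\frac16$, along a density one subsequence. To our knowledge no better rate has been proved in this setting. Our main result (Theorem \ref{MAIN}) replaces it by $\lambda^{1/4}$ under the same hypotheses.

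We first fix the terminology. Eigenfunctions on a surface $(M,g)$ are real valued and satisfy
$$\Delta u=-\lambda u,\qquad \int_M u^2\,dV_g=1.$$
The nodal domains of $u$ are the components of $M\setminus Z_u$, where $Z_u=u^{-1}(0)$, and $N(u)$ is their number. A \emph{reflection} is an orientation reversing isometric involution $\sigma$ whose fixed set $H=\Fix(\sigma)$ is non-empty. On a closed surface, $H$ is a finite union of disjoint simple closed geodesics. We call $u$ even or odd if $u\circ\sigma=u$ or $u\circ\sigma=-u$. An \emph{arc} is a compact embedded geodesic segment $\beta\subset H$ of positive length. We write $N_\beta(u)$ for the number of nodal domains whose closure meets $\beta$, so that $N(u)\ge N_\beta(u)$.

\begin{theorem}\label{MAIN}
Let $M$ be a compact Riemann surface of genus $\mathfrak g\ge2$ with an anti-holomorphic involution $\sigma$ such that $\Fix(\sigma)\ne\emptyset$. Let $g$ be a $\sigma$-invariant $C^\infty$ metric of negative curvature, and let $\beta\subset\Fix(\sigma)$ be an arc. There is a constant $c=c(g,\beta)>0$ with the following property. If $\{u_j\}$ is an orthonormal eigenbasis of $L^2_{even}(M)$, or of $L^2_{odd}(M)$, then
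$$N(u_j)\ \ge\ N_\beta(u_j)\ \ge\ c\,\lambda_j^{1/4}$$
for all $j$ in a subset of $\mathbb N$ of density one.
\end{theorem}

The only eigenfunctions we discard are those discarded by the quantum ergodicity theorem. To make this precise, call $(M,g,\sigma)$ \emph{admissible} if $\sigma$ is a reflection and one of the following holds:
\begin{itemize}
\item $M$ is a closed connected oriented surface without conjugate points;
\item $M=\Gamma\backslash\mathbb H$ for a lattice $\Gamma\subset PSL_2(\R)$. Cusps and cone points are allowed, and arcs are required to avoid the cone points.
\end{itemize}
Put $h=\lambda^{-1/2}$. A sequence of eigenfunctions with $\lambda\to\infty$ has \emph{semi-classical measure} $\mu$ if $\langle Op_h(a)u,u\rangle\to\int a\,d\mu$ for all $a\in C_c^\infty(T^*M)$. Such a measure is carried by $S^*M$ and is invariant under the geodesic flow \cite{Zw}. The sequence is \emph{quantum ergodic} (QE) if $\mu$ is normalized Liouville measure. Let $S_\beta(u)$ be the number of sign changes along $\beta$ of $u$ when $u$ is even, and of the normal derivative of $u$ when $u$ is odd.

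\begin{theorem}\label{QE}
Let $(M,g,\sigma)$ be admissible and let $\beta$ be an arc. There is $c=c(g,\beta)>0$ such that all but finitely many terms of any QE sequence of even or odd eigenfunctions satisfy
\begin{equation}\label{BOUND}
S_\beta(u)\ge c\,\lambda^{1/4},\qquad N_\beta(u)\ge c\,\lambda^{1/4}.
\end{equation}
\end{theorem}

Lindenstrauss \cite{Li} proved that on a compact congruence surface attached to a quaternion algebra over $\mathbb Q$, every sequence of Hecke--Maass forms with $\lambda\to\infty$ is QE. By \cite{Li} and Soundararajan \cite{Sou}, the same is true of Hecke--Maass cusp forms on the modular surface. Hence:

\begin{cor}\label{HECKE}
Let $M$ be the modular surface with $\sigma(z)=-\bar z$, or a compact congruence surface over $\mathbb Q$ with a reflection $\sigma$, and let $\beta$ be an arc. Then \eqref{BOUND} holds for every even or odd Hecke--Maass cusp form with sufficiently large eigenvalue.
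\end{cor}

In terms of the spectral parameter $t\sim\sqrt\lambda$, this raises the bound $t^{1/6-\epsilon}$ of \cite{Zen} to $t^{1/2}$.

Our last result concerns the exceptional set in Theorem \ref{MAIN}. A small loss in the exponent makes this set smaller by a power of $\lambda$, although no power rate of quantum ergodicity is known.

\begin{theorem}\label{EXC}
In the setting of Theorem \ref{MAIN} there is $C=C(g,\beta)$ such that, for all $\lambda\ge4$ and $R\ge1$,
$$\#\big\{j:\ \sqrt{\lambda_j}\in[\sqrt\lambda,\sqrt\lambda+1],\ N_\beta(u_j)\le R\big\}\le C R\,\lambda^{1/4}(\log\lambda)^2 .$$
In particular, for $0<\delta\le\frac14$, all but $O(\lambda^{1-\delta}(\log\lambda)^2)$ of the $\asymp\lambda$ eigenfunctions with $\lambda_j\le\lambda$ have more than $\lambda^{1/4-\delta}$ nodal domains.
\end{theorem}

\begin{rem}
The expected order of $S_\beta$ and $N_\beta$ is $\lambda^{1/2}$. For cusp forms on the modular surface, the bound $\lambda^{1/2-\epsilon}$ is known under unproved moment hypotheses \cite{Ki,KKL,Zen}. We do not reach this order. Nor do we remove the exceptional set from Theorem \ref{MAIN}; by Theorem \ref{QE}, the quantum unique ergodicity conjecture would do so.
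\end{rem}

\subsection{Notation for Cauchy data and their averages}

From now on $(M,g,\sigma)$ is admissible and the arc $\beta$ is fixed. We parametrize $\beta$ by arc length $s\in I=[0,L]$ and use Fermi coordinates $(s,r)$ near $\beta$, so that $\sigma(s,r)=(s,-r)$. Put $I'=[L/4,3L/4]$ and fix a non-zero smooth function $\chi$, supported in the interior of $I'$, with $0\le\chi\le1$. Constants $C,c>0$ may depend on these data but not on the eigenfunction. Dependence on the time parameter $T$ below is always displayed.

Set $\kappa=0$ for even $u$ and $\kappa=1$ for odd $u$. The non-trivial part of the Cauchy data of $u$ is
$$f(s)=(h\partial_r)^\kappa u(s,0).$$
Precisely, $S_\beta(u)$ is the supremum of all $n\ge0$ for which there are $s_0<\dots<s_n$ in $I$ with $f(s_{i-1})f(s_i)<0$ for $1\le i\le n$. When it is finite, we fix a set $\zcal$ of $S_\beta(u)$ points that cuts $I$ into intervals on each of which $f\ge0$ or $f\le0$.

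We work with the integral of $f$ over one wavelength,
\begin{equation}\label{FDEF}
F(s)=\int_{-\pi}^{\pi}f(s+hy)\,dy=k(hD)f(s),\qquad k(\xi)=\frac{2\sin\pi\xi}{\xi},
\end{equation}
where $D=-i\partial_s$. Whenever $F$ occurs we assume $h<\min(1,L/4\pi)$, so that $F|_{I'}$ depends only on $f|_I$. The operator $k(hD)$ preserves positivity, so a sign change of $F$ forces a nearby sign change of $f$. Its symbol also vanishes in the glancing directions $\xi=\pm1$. As a result the function
\begin{equation}\label{PDEF}
p_\kappa(\xi)=k(\xi)^2(1-\xi^2)^{\kappa-\frac12}\,\mathbf 1_{(-1,1)}(\xi)
\end{equation}
is bounded and continuous on $\R$, even when $\kappa=0$.

\subsection{The main steps of the proof}

The proofs in \cite{GRS,JZ,Z2,Zen} use a sup-norm bound to prevent $f$ from concentrating. For a general negatively curved metric, the available bound \cite{Be} still allows the mass of $f$ to sit in about $\log\lambda$ intervals of length $h$, and so it can only give logarithmic counts. We instead estimate the mass in many such intervals at once. There are three steps.

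\begin{itemize}
\item[(i)] $F$ has mass $o(1)$ on every set of measure $o(h^{1/2})$. This is the main new ingredient, and it holds for all eigenfunctions.
\item[(ii)] Along a QE sequence, $F$ is negatively correlated with a translate of itself by $O(h)$. Hence a definite amount of its mass lies within $O(h)$ of the sign changes of $f$.
\item[(iii)] For most eigenfunctions, having few sign changes forces $\|f\|_{L^1}$ to be small. This step is needed only for Theorem \ref{EXC}.
\end{itemize}

The precise form of (i) is as follows.

\begin{prop}\label{NC}
For every $T\ge1$, every even or odd eigenfunction and every $v\in L^2(I')$,
\begin{equation}\label{NC1}
\Big|\int_{I'}Fv\,ds\Big|^2\le\frac CT\|v\|_{L^2}^2+C_Th^{-1/2}\|v\|_{L^1}^2 .
\end{equation}
Consequently, for every measurable $E\subset I'$,
\begin{equation}\label{NC2}
\int_EF^2\,ds\le\frac CT+C_Th^{-1/2}|E| .
\end{equation}
\end{prop}

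The proof is a duality argument in the manner of the Hal\'asz--Montgomery large values method \cite{Mo}. Related splittings of the spectral kernel were used by Sogge \cite{So2} and Xi--Zhang \cite{XZ}, following an idea of Bourgain, to improve critical $L^p$ bounds.

\begin{prop}\label{CORR}
Consider a sequence of eigenfunctions of parity $\kappa$ with semi-classical measure $\mu$. For each $t\in\R$ the limit
$$\ccal(t)=\lim\int\chi(s)F(s)F(s+th)\,ds$$
exists along the sequence.
\begin{itemize}
\item[(a)] If the sequence is QE, then
$$\ccal(t)=\frac{2}{\pi\Area(M)}\int\chi\,ds\int p_\kappa(\xi)\cos(t\xi)\,d\xi ,$$
and this is negative for some $t>0$ depending only on $\kappa$.
\item[(b)] If $\supp\mu=S^*M$, then $\ccal(0)>0$.
\end{itemize}
\end{prop}

The formula in (a) is a version of the quantum ergodic restriction theorem of Christianson--Toth--Zelditch \cite{CTZ}, and (b) is a version of the lower bound for Cauchy data of Galkowski--Zelditch \cite{GZ}. We give a local proof that covers both. The use of a negative Fourier transform to detect sign changes is due to Jang--Jung \cite{JJ}, and its formulation through shifted correlations to Jung--Young \cite{JY}. The covering argument that turns a negative correlation into a count appears in Zenz \cite{Zen}, who also uses a multiplier vanishing at $\xi=\pm1$.

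\begin{prop}\label{KUZ}
Let $\Lambda\ge2$, and let $\{u_j\}$ be an orthonormal family of eigenfunctions of parity $\kappa$ with $\sqrt{\lambda_j}\in[\Lambda,\Lambda+1]$ and Cauchy data $f_j$. Then
$$\sum_j\frac{\|f_j\|_{L^1(I)}^2}{1+S_\beta(u_j)}\le C(\log\Lambda)^2 .$$
\end{prop}

This refines the comparison of $\int|f|$ with $|\int f|$ made in \cite{GRS,JZ,Z2}. It rests on a Kuznecov bound in the sense of \cite{Z1}, uniform over all subintervals of $I$.

Here is how (i) and (ii) combine; the details are in \S\ref{CONCLUSION}. Let $E$ be the $O(h)$-neighborhood of the sign changes, so that $|E|\le ChS_\beta(u)$. Then
$$c\le\int_EF^2\,ds\le\frac CT+C_Th^{1/2}S_\beta(u).$$
Choosing $T$ with $C/T\le c/2$ gives $S_\beta(u)\ge c'h^{-1/2}=c'\lambda^{1/4}$.

\begin{rem}
The time $T$ is large but independent of $\lambda$. The exponential growth of the geodesic flow, which confines the method of \cite{Z2} to logarithmic scales, therefore affects only the constant $C_T$. No small scale quantum ergodicity is used.
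\end{rem}

\section{Proof of Proposition \ref{NC}}

Write $M=\Gamma\backslash X$, where $X$ is the universal cover or $\mathbb H$. In both cases $\exp_y:T_yX\to X$ is a diffeomorphism for every $y$. Fix a lift $\tilde\beta$ of $\beta$. Since $\beta$ is compact, embedded and free of cone points,
\begin{equation}\label{SEP}
d_0:=\inf_{\gamma\in\Gamma\setminus\{1\}}d(\tilde\beta,\gamma\tilde\beta)>0 .
\end{equation}

\subsection{A positive spectral kernel}

Fix an even Schwartz function $\rho\ge0$ with $\rho(0)=1$ and $\supp\hat\rho\subset(-1,1)$. For $T>0$ and $0<h\le1$ put
\begin{equation}\label{MDEF}
\begin{split}
m(\tau)&=\rho(T(\tau-h^{-1}))+\rho(T(\tau+h^{-1}))\\
&=\frac1{\pi T}\int\hat\rho(t/T)\cos(t/h)\cos(t\tau)\,dt .
\end{split}
\end{equation}
By finite propagation speed, the kernel $K_X(x,y)$ of $m(\sqrt{-\Delta_X})$ vanishes for $d(x,y)\ge T$. The kernel of $m(\sqrt{-\Delta_M})$ is the locally finite sum
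$$K_M(x,y)=\sum_{\gamma\in\Gamma}K_X(x,\gamma y).$$
We denote its Cauchy data on $\beta\times\beta$ by
$$\kcal(s,s')=(h\partial_r)^\kappa(h\partial_{r'})^\kappa K_M\big((s,r),(s',r')\big)\big|_{r=r'=0}.$$

Let $\{u_j\}$ be any finite orthonormal family of eigenfunctions. Since $m\ge0$, the operator $m(\sqrt{-\Delta_M})-\sum_jm(\sqrt{\lambda_j})\,u_j\otimes u_j$ is non-negative. Its kernel is smooth, so by mollification its quadratic form is non-negative on compactly supported distributions. Thus for $w\in L^1(I)$,
\begin{equation}\label{POS}
\sum_jm(\sqrt{\lambda_j})\Big|\int_Iw(s)\,(h\partial_r)^\kappa u_j(s,0)\,ds\Big|^2\le\iint\kcal(s,s')w(s)\overline{w(s')}\,ds\,ds' .
\end{equation}

\subsection{Review of the Hadamard parametrix}

Choose a smooth orthonormal frame on $X$ that equals $(\partial_s,\partial_r)$ along $\tilde\beta$. Let $z(x,y)\in\R^2$ be the vector of components of $\exp_y^{-1}x$ in this frame. Then $z$ is smooth and $|z(x,y)|=d(x,y)$. The Hadamard parametrix (\cite{Be}, \cite[\S17.4]{Ho}, \cite{So1}) states that for a sufficiently large integer $n$,
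\begin{equation}\label{HAD}
\cos(t\sqrt{-\Delta_X})(x,y)=\sum_{\nu=0}^n\frac{q_\nu(x,y)}{(2\pi)^2}\int_{\R^2}e^{iz(x,y)\cdot\zeta}c_\nu(t,|\zeta|)\,d\zeta+\mathcal R(t,x,y).
\end{equation}
Here the $q_\nu$ are smooth, $q_0(x,x)=1$, and
$$c_0(t,\tau)=\cos t\tau,\qquad c_\nu(t,\tau)=\frac t2\int_0^tc_{\nu-1}(t',\tau)\,dt'.$$
The remainder $\mathcal R$ and its $(x,y)$-derivatives of order at most two are locally bounded on $\R\times X\times X$.

Let $m_\nu(\tau)$ be the integral in \eqref{MDEF} with $\cos t\tau$ replaced by $c_\nu(t,\tau)$, so that $m_0=m$. For every $l$,
\begin{equation}\label{MNU}
|m_\nu(\tau)|\le C_{T,l}\,h^\nu(1+|\tau-h^{-1}|)^{-l},\qquad\tau\ge0 .
\end{equation}
For $\tau\le1$ this follows by integration by parts against $\cos(t/h)$. For $\tau\ge1$, induction shows that $c_\nu$ is even in $t$ and is a linear combination of terms $t^a\tau^{-b}e^{\pm it\tau}$ with $b\ge\nu$. Each term contributes $O_{T,l}(\tau^{-\nu}(1+|\tau-h^{-1}|)^{-l})$ for every $l$, and $\tau^{-1}\le h(1+|\tau-h^{-1}|)$.

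Put
$$G_\nu(z)=(2\pi)^{-2}\int e^{iz\cdot\zeta}m_\nu(|\zeta|)\,d\zeta,\qquad G=G_0.$$
The Fourier transform of a smooth density on the unit circle is $O((1+|z|)^{-1/2})$. In polar coordinates, \eqref{MNU} therefore gives
\begin{equation}\label{GEST}
|(h\partial_z)^\alpha G_\nu(z)|\le C_T\,h^{\nu}\min\big(h^{-1},\,h^{-1/2}|z|^{-1/2}\big),\qquad|\alpha|\le2 .
\end{equation}
Inserting \eqref{HAD} into \eqref{MDEF}, we find
\begin{equation}\label{KX}
K_X(x,y)=q_0(x,y)\,G(z(x,y))+O_T(1)
\end{equation}
locally uniformly. The remainder stays $O_T(1)$ after up to two derivatives $h\partial_x$, $h\partial_y$.

\subsection{The kernel along the arc}

Define
$$B_\kappa(y)=\int_0^{2\pi}e^{iy\cos\theta}\sin^{2\kappa}\theta\,d\theta=2\int_{-1}^1e^{iy\xi}(1-\xi^2)^{\kappa-\frac12}\,d\xi .$$
Both $B_\kappa$ and $B_\kappa'$ are $O((1+|y|)^{-1/2})$.

\begin{lem}\label{KERNEL}
Let $c_\rho=(2\pi)^{-2}\int\rho$. Uniformly for $s,s'\in I$,
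$$\kcal(s,s')=\frac{c_\rho}{Th}B_\kappa\Big(\frac{s-s'}h\Big)+O_T(h^{-1/2}).$$
\end{lem}

\begin{proof}
The number of $\gamma\ne1$ contributing to $\kcal$ is $O_T(1)$. By \eqref{SEP}, \eqref{GEST} and \eqref{KX}, each contributes $O_T(h^{-1/2})$.

Let $\kcal_1$ be the term $\gamma=1$. Since $\tilde\beta$ is a geodesic, $z=(s-s',0)$ when $r=r'=0$. If also $s=s'$, then $\partial_rz=(0,1)=-\partial_{r'}z$. Apply $(h\partial_r)^\kappa(h\partial_{r'})^\kappa$ to \eqref{KX}. A term in which $G$ is differentiated fewer than $2\kappa$ times has a spare factor $h$, and is $O_T(1)$ by \eqref{GEST}. Hence
\begin{equation}\label{K1}
\kcal_1(s,s')=\sum_{|\alpha|=2\kappa}b_\alpha(s,s')\,\big((h\partial_z)^\alpha G\big)(s-s',0)+O_T(1),
\end{equation}
where the $b_\alpha$ are smooth, independent of $h$ and $T$, and satisfy
$$\sum_{|\alpha|=2\kappa} b_\alpha(s,s)\partial_z^\alpha=(-\partial_{z_2}^2)^\kappa .$$
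By \eqref{GEST}, replacing $b_\alpha(s,s')$ by $b_\alpha(s,s)$ costs $O_T(|s-s'|^{1/2}h^{-1/2})$. In polar coordinates we are left with
$$(2\pi)^{-2}\int_0^\infty m(\tau)\,B_\kappa(\tau(s-s'))\,(h\tau)^{2\kappa}\tau\,d\tau .$$
By \eqref{MNU}, replacing $(h\tau)^{2\kappa}\tau$ by $h^{-1}$ costs $O_T(1)$. For $|y|\le L$, the bound on $B_\kappa'$ gives
$$|B_\kappa(\tau y)-B_\kappa(y/h)|\le C|\tau^{1/2}-h^{-1/2}|\le Ch^{1/2}|\tau-h^{-1}| .$$
So replacing $B_\kappa(\tau(s-s'))$ by $B_\kappa((s-s')/h)$ costs $O_T(h^{-1/2})$. Finally, $\int_0^\infty m\,d\tau=T^{-1}\int\rho$.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{NC}}

Apply \eqref{POS} to the single eigenfunction $u$, with $h=\lambda^{-1/2}$. Since $m(h^{-1})\ge1$, Lemma \ref{KERNEL} gives
\begin{equation}\label{DUAL}
\Big|\int_Ifw\,ds\Big|^2\le\frac{2c_\rho}{Th}\int_{-1}^1|\hat w(\xi/h)|^2(1-\xi^2)^{\kappa-\frac12}d\xi+C_Th^{-1/2}\|w\|_{L^1}^2 .
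\end{equation}
Extend $v$ by zero and take $w=k(hD)v$. Then $w$ is supported in $I$, and
$$\int fw=\int Fv,\qquad\|w\|_{L^1}\le2\pi\|v\|_{L^1},\qquad\hat w(\xi/h)=k(\xi)\hat v(\xi/h).$$
By Plancherel's theorem, the first term on the right of \eqref{DUAL} is
$$\frac{2c_\rho}{Th}\int p_\kappa(\xi)|\hat v(\xi/h)|^2d\xi\le\frac{4\pi c_\rho\|p_\kappa\|_\infty}{T}\|v\|_{L^2}^2 .$$
This proves \eqref{NC1}. For \eqref{NC2}, take $v=F\mathbf 1_E$ and use $\|v\|_{L^1}^2\le|E|\,\|v\|_{L^2}^2$. \qed

\medskip
We record one more consequence. With $T=1$, Lemma \ref{KERNEL} gives $|\kcal(s,s')|\le Ch^{-1/2}|s-s'|^{-1/2}$. By \eqref{POS} and Schur's test,
\begin{equation}\label{BGT}
\|f\|_{L^2(I)}^2\le Ch^{-1/2}.
\end{equation}
For $\kappa=0$ this is the restriction bound of Burq--G\'erard--Tzvetkov \cite{BGT}.

\section{Proof of Proposition \ref{CORR}}

As in \cite{CTZ}, we pass from $M$ to $\beta$ by a Rellich identity, written here as an energy identity in the normal variable.

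\subsection{The Rellich identity}

In Fermi coordinates $g=dr^2+\Theta(s,r)^2ds^2$. We have $\Theta(s,0)=1$, and $\partial_r\Theta(s,0)=0$ because $\beta$ is a geodesic. Let $(\xi,\eta)$ be dual to $(s,r)$, so that $S^*M$ is given by $\eta^2+\Theta^{-2}\xi^2=1$. Fix $\omega\in C_c^\infty(-1,1)$ with $\omega\ge0$ and $\int\omega=1$, and put $\omega_\epsilon(r)=\epsilon^{-1}\omega(r/\epsilon)$. Unmarked inner products and norms in this section are those of $L^2(I,ds)$.

\begin{lem}\label{RELLICH}
Let $a$ be the Fourier transform of a continuous compactly supported function on $\R$. Along the sequence of Proposition \ref{CORR},
$$\lim_{h\to0}\big\langle\chi\,a(hD)(1-h^2D^2)^{1-\kappa}f,f\big\rangle=\lim_{\epsilon\to0}2\int\omega_\epsilon(r)\chi(s)a(\xi)\eta^2\,d\mu ,$$
and both limits exist.
\end{lem}

\begin{proof}
The function $U=\Theta^{1/2}u$ satisfies $U^2\,ds\,dr=u^2\,dV_g$ and
\begin{equation}\label{UEQ}
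h^2\partial_r^2U+QU=h^2VU,\qquad Q=1+h^2\partial_s\Theta^{-2}\partial_s ,
\end{equation}
with $V$ smooth and independent of $h$. Let $A=\chi\,a(hD)$. Its kernel is supported where $s\in\supp\chi$ and $|s-s'|=O(h)$, so for small $h$ no boundary terms arise in $s$. Put
$$\ecal(r)=\langle A\,h\partial_rU,h\partial_rU\rangle+\langle AQU,U\rangle .$$
At $r=0$ we have $U=u$, $\partial_rU=\partial_ru$ and $Q=1-h^2D^2$. By parity one of the two terms vanishes there, so $\ecal(0)$ is the inner product in the statement.

Differentiating, and using \eqref{UEQ} and the symmetry of $Q$, we get
\begin{align*}
\ecal'(r)={}&\langle h^{-1}[A,Q]\,h\partial_rU,U\rangle+\langle A(\partial_rQ)U,U\rangle\\
&+h\langle AVU,h\partial_rU\rangle+h\langle A\,h\partial_rU,VU\rangle .
\end{align*}
Write $\|U\|_{H^2_h}=\sum_{l\le2}\|(hD)^lU\|$. All derivatives of $a$ are bounded, so by the semi-classical calculus \cite[Chapter 4]{Zw} the adjoint of $h^{-1}[A,Q]$ is uniformly bounded from $H_h^2$ to $L^2$. Since $\partial_r\Theta(s,0)=0$, the operator $\partial_rQ:H_h^2\to L^2$ has norm $O(|r|)$. Thus
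$$|\ecal'(r)|\le C_a\|h\partial_rU\|\,\|U\|_{H_h^2}+C_a|r|\,\|U\|_{H_h^2}^2 .$$
By interior elliptic estimates, $\int\|U\|_{H_h^2}^2dr\le C$ over a fixed neighborhood of $r=0$. Integrating in $r$ and using Cauchy--Schwarz, we obtain
\begin{equation}\label{OSC}
\limsup_{h\to0}\sup_{|r|\le\epsilon}|\ecal(r)-\ecal(0)|\le C_a\Big(\int_{\{s\in I,\,|r|\le\epsilon\}}\eta^2\,d\mu\Big)^{1/2}+C_a\epsilon .
\end{equation}
The hypersurface $\{r=0,\ \eta\ne0\}$ is transverse to the geodesic flow, so the invariant measure $\mu$ gives it no mass. The right side of \eqref{OSC} therefore tends to $0$ with $\epsilon$.

For fixed $\epsilon$, the average $\int\omega_\epsilon\ecal\,dr$ is a matrix element of a semi-classical pseudo-differential operator in $(s,r)$. The eigenfunctions are microlocalized on $S^*M$, so its symbol may be cut off to compact support. Hence
\begin{align*}
\lim_{h\to0}\int\omega_\epsilon\ecal\,dr&=\int\omega_\epsilon(r)\chi(s)a(\xi)\big(\eta^2+1-\Theta^{-2}\xi^2\big)\,d\mu\\
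&=2\int\omega_\epsilon(r)\chi(s)a(\xi)\eta^2\,d\mu .
\end{align*}
Together with \eqref{OSC}, this shows that $\ecal(0)$ is a Cauchy sequence with the stated limit.
\end{proof}

\subsection{The limit of the correlations}

We take
\begin{equation}\label{ADEF}
a(\xi)=e^{it\xi}k(\xi)^2(1-\xi^2)^{\kappa-1}.
\end{equation}
Since $k(\pm1)=0$, this is an entire function of exponential type, and it is integrable on $\R$. By the Paley--Wiener theorem, Lemma \ref{RELLICH} applies to it. The commutator $[\chi,k(hD)]$ is $O(h)$ on $L^2$, so \eqref{BGT} gives
$$\big\langle\chi\,k(hD)^2e^{ithD}f,f\big\rangle=\int\chi(s)F(s)F(s+th)\,ds+O(h^{1/2}).$$
Hence $\ccal(t)$ exists, and
\begin{equation}\label{CT}
\ccal(t)=\lim_{\epsilon\to0}2\int\omega_\epsilon(r)\chi(s)a(\xi)\eta^2\,d\mu .
\end{equation}

\subsection{Proof of (a)}

Writing $\xi=\Theta\cos\theta$ and $\eta=\sin\theta$, normalized Liouville measure is $(2\pi\Area(M))^{-1}\Theta\,ds\,dr\,d\theta$. The stated formula follows from \eqref{CT} and
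$$\int_0^{2\pi}a(\cos\theta)\sin^2\theta\,d\theta=2\int p_\kappa(\xi)\cos(t\xi)\,d\xi=2\hat p_\kappa(t).$$

Suppose that $\hat p_\kappa\ge0$ everywhere. Then the continuous function $p_\kappa$ is the Fourier transform of a finite positive measure. Since $p_\kappa$ is smooth near $0$, all moments of this measure are finite, and so $p_\kappa$ is smooth on all of $\R$. This is false, because $p_\kappa(\xi)\sim c(1-\xi)^{\kappa+3/2}$ as $\xi\uparrow1$. As $\hat p_\kappa$ is even and $\hat p_\kappa(0)>0$, it is negative at some $t>0$. \qed

\subsection{Proof of (b)}

When $t=0$, the function \eqref{ADEF} is real, Lipschitz, non-negative on $[-1,1]$ and positive at $0$. On $S^*M$ we have $|\xi|\le\Theta=1+O(r^2)$, hence $a(\xi)\ge-Cr^2$. The negative part of the integrand in \eqref{CT} thus contributes $O(\epsilon)$.

Choose $s_0$ with $\chi(s_0)>0$. Let $\Sigma$ be a small neighborhood of the point $(s,r,\xi,\eta)=(s_0,0,0,1)$ in $S^*M\cap\{r=0\}$. Flowing for a short time, we obtain a flow box $\Sigma\times(-\delta,\delta)$ on which $\eta\ge\frac12$ and $\chi a\eta^2\ge c>0$. By invariance $\mu=\mu_\Sigma\otimes d\tau$ on this box, where $\tau$ is the flow time. Since $\mu$ has full support, $\mu_\Sigma(\Sigma)>0$. Along each orbit $dr/d\tau=\eta\in[\frac12,1]$, so $\int\omega_\epsilon(r)\,d\tau\ge1$ for $\epsilon<\delta/2$. It follows that $\ccal(0)\ge2c\,\mu_\Sigma(\Sigma)>0$. \qed

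\section{Proof of Proposition \ref{KUZ}}

\subsection{A Kuznecov bound for all intervals}

\begin{lem}\label{PERIODS}
Under the hypotheses of Proposition \ref{KUZ}, for every interval $Y\subset I$,
$$\sum_j\Big|\int_Yf_j\,ds\Big|^2\le C|Y|,\qquad\text{and also}\qquad\sum_j\|f_j\|_{L^2(I)}^2\le C\Lambda .$$
\end{lem}

\begin{proof}
We use \eqref{POS} with $h=\Lambda^{-1}$. Fix $T<d_0$ so small that $\rho(T\tau)\ge\frac12$ for $|\tau|\le1$. Since $\lambda_j^{-1/2}\le h$, we get
$$\sum_j\Big|\int f_jw\,ds\Big|^2\le2\iint\kcal(s,s')w(s)\overline{w(s')}\,ds\,ds' .$$
Letting $w$ tend to a point mass gives $\sum_jf_j(s)^2\le2\kcal(s,s)\le C\Lambda$, which proves the second bound.

For the first, take $w=\mathbf 1_Y$. As $T<d_0$, we have $\kcal=\kcal_1$, which is given by \eqref{K1}. The remainder there contributes $O(|Y|^2)$. The trivial bound and one integration by parts in each variable give
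$$\Big|\iint_{Y\times Y}b_\alpha(s,s')e^{i(s-s')\zeta_1}\,ds\,ds'\Big|\le C\min(|Y|,|\zeta_1|^{-1})^2 .$$
So the sum in \eqref{K1} contributes at most
$$C\int_0^\infty m(\tau)(h\tau)^{2\kappa}\Big(\tau\int_0^{2\pi}\min\big(|Y|,|\tau\cos\theta|^{-1}\big)^2d\theta\Big)d\tau .$$
The zeros of $\cos\theta$ are simple, so the expression in parentheses is at most $C\int_0^\infty\min(|Y|,x^{-1})^2dx=2C|Y|$. The remaining integral in $\tau$ is bounded by \eqref{MNU}.
\end{proof}

\subsection{Dyadic decomposition}

The intervals on which $f_j$ keeps its sign depend on $j$. We deal with this as in the proof of the Rademacher--Menshov inequality. Let $n=\lceil\log_2\Lambda\rceil$, and for $0\le l\le n$ let $\mathcal D_l$ be the partition of $I$ into $2^l$ equal intervals. Fix $j$ with $S=S_\beta(u_j)$ finite, and call a dyadic interval \emph{mixed} if its interior meets $\zcal$. Each $\mathcal D_l$ has at most $S$ mixed members.

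The interval $I$ is partitioned into the maximal unmixed dyadic intervals of generation at most $n$ and the mixed members of $\mathcal D_n$. A maximal unmixed interval is either $I$ or a child of a mixed interval, so each generation has at most $2S+1$ of them. On each of them $\int|f_j|=|\int f_j|$. By Cauchy--Schwarz,
$$\|f_j\|_{L^1(I)}\le(2S+1)^{1/2}\sum_{l=0}^n\Big(\sum_{Y\in\mathcal D_l}\Big|\int_Yf_j\Big|^2\Big)^{1/2}+(2^{-n}LS)^{1/2}\|f_j\|_{L^2(I)} .$$
Therefore
$$\frac{\|f_j\|_{L^1(I)}^2}{1+S_\beta(u_j)}\le C(n+1)\sum_{l=0}^n\sum_{Y\in\mathcal D_l}\Big|\int_Yf_j\Big|^2+\frac C\Lambda\|f_j\|_{L^2(I)}^2 .$$
By Lemma \ref{PERIODS}, the sum of the right side over $j$ is at most $C(n+1)^2$. \qed

\section{Conclusion of the proofs}\label{CONCLUSION}

\subsection{From sign changes to nodal domains}

We use the Euler characteristic argument of \cite{GRS,JZ}. The following version treats both parities and does not require $H$ to separate $M$. Let $\overline M$ be the closed surface obtained by filling in the cusps of $M$, if any, and let $\mathfrak g$ be its genus.

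\begin{lem}\label{TOP}
Every even or odd eigenfunction satisfies $N_\beta(u)\ge\frac14S_\beta(u)-\mathfrak g$.
\end{lem}

\begin{proof}
Let $x_0,\dots,x_n$, $n\ge1$, be interior points of $\beta$, in order, at which $f$ has alternating signs. For either parity, $u$ has the sign of $f(x_i)$ on a small half-disc in $\{r>0\}$ centered at $x_i$. This half-disc lies in a component $D_i$ of $M\setminus(Z_u\cup H)$, and $D_{i-1}\ne D_i$. Let $d$ be the number of distinct sets among the $D_i$.

Slit $\overline M$ along $\beta$ and glue a disc into the opening. The new surface again has genus $\mathfrak g$. Regard the $x_i$ as points of the upper lip of the slit, and choose $y_i$ on this lip between $x_{i-1}$ and $x_i$. Join $y_i$ to $x_{i-1}$ and $x_i$ along the lip, and to the center of the disc along a radius. For each of the $d$ components $D$, join the points $x_i$ with $D_i=D$ by an embedded tree that otherwise lies in $D$, and contract this tree to a point.

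The result is a connected bipartite graph, with the $y_i$ as one class of vertices, embedded in a surface of genus $\mathfrak g$. It has $n+d+1$ vertices and $3n$ edges. It has no multiple edges because $D_{i-1}\ne D_i$. Every face therefore has at least four sides, so there are at most $3n/2$ faces. Euler's inequality gives
$$(n+d+1)-3n+\tfrac32n\ge2-2\mathfrak g,\qquad\text{that is,}\qquad d\ge\tfrac n2+1-2\mathfrak g .$$

It remains to check that a nodal domain $\Omega$ contains at most two of the $d$ components. If $u$ is odd, then $H\subset Z_u$ and each $D_i$ is itself a nodal domain. If $u$ is even and $D_i\subset\Omega$, then $x_i\in\Omega$, so $\sigma\Omega=\Omega$. The quotient $\Omega/\sigma$ is a connected surface with boundary $\Omega\cap H$. Its interior is connected and is doubly covered by $\Omega\setminus H$, which thus has at most two components. Hence $N_\beta(u)\ge d/2\ge n/4-\mathfrak g$.
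\end{proof}

For even $u$, the domains just found meet $\beta$ itself. They are the inert domains counted in \cite{GRS,Zen}.

\subsection{Proof of Theorem \ref{QE}}

We may assume that the sequence has a fixed parity. By Proposition \ref{CORR}(a) there are $t,c_0>0$, independent of the sequence, such that all but finitely many of its terms satisfy
\begin{equation}\label{NEG}
\int\chi(s)F(s)F(s+th)\,ds\le-c_0 .
\end{equation}
Take such a term with $h$ small. We may assume that $S_\beta(u)$ is finite. Put
$$E=\{s\in I':\operatorname{dist}(s,\zcal)\le(t+\pi)h\},\qquad\text{so that}\quad|E|\le2(t+\pi)h\,S_\beta(u).$$
Suppose that $s\in\supp\chi$ and $F(s)F(s+th)<0$. By \eqref{FDEF}, $f$ takes both signs on $[s-\pi h,s+(t+\pi)h]$. This interval must then contain a point of $\zcal$, and so $s$ and $s+th$ both lie in $E$. By \eqref{NEG}, Cauchy--Schwarz and \eqref{NC2},
\begin{align*}
c_0&\le\int_{E\cap(E-th)}|F(s)F(s+th)|\,ds\le\int_EF^2\,ds\\
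&\le\frac CT+2(t+\pi)C_T\,h^{1/2}S_\beta(u).
\end{align*}
Now fix $T=\max(1,2C/c_0)$. Then
$$S_\beta(u)\ge\frac{c_0}{4(t+\pi)C_T}\,\lambda^{1/4}.$$
Lemma \ref{TOP} gives the bound for $N_\beta(u)$. \qed

\subsection{Proof of Theorem \ref{MAIN}}

A negatively curved closed surface has no conjugate points, so $(M,g,\sigma)$ is admissible. Its geodesic flow is ergodic. Complete $\{u_j\}$ to an orthonormal eigenbasis of $L^2(M)$. By the quantum ergodicity theorem of Shnirelman, Zelditch and Colin de Verdi\`ere (see \cite[Chapter 15]{Zw}), this basis becomes a QE sequence once a subsequence of density zero is removed. By Weyl's law for the Neumann and Dirichlet problems on $M/\sigma$, the even and the odd eigenfunctions each have density $\frac12$ in the full basis. So $\{u_j\}$ has a QE subsequence of density one, and Theorem \ref{QE} applies to it. \qed

\subsection{Proof of Theorem \ref{EXC}}

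We use the theorem of Dyatlov--Jin--Nonnenmacher \cite{DJN}: on a closed connected surface with Anosov geodesic flow, and in particular in negative curvature, every semi-classical measure of eigenfunctions has support equal to $S^*M$.

Since $M$ is compact, every sequence of eigenfunctions with $\lambda\to\infty$ has a subsequence with a semi-classical measure. By \cite{DJN} and Proposition \ref{CORR}(b), the quantity $P=\int\chi F^2\,ds$ cannot tend to zero along any such sequence of fixed parity. Hence $P\ge c_1>0$ for \emph{all} even or odd eigenfunctions with large eigenvalue. Taking $v=\chi F$ in \eqref{NC1} gives
$$P^2\le\frac CTP+4\pi^2C_Th^{-1/2}\|f\|_{L^1(I)}^2 .$$
With $T$ fixed so that $C/T\le c_1/2$, we conclude that all these eigenfunctions satisfy
\begin{equation}\label{L1}
\|f\|_{L^1(I)}^2\ge c\,h^{1/2}.
\end{equation}
We combine \eqref{L1} with Proposition \ref{KUZ} for $\Lambda=\sqrt\lambda$. After enlarging $C$ to absorb the finitely many low eigenvalues, this gives
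$$\sum_{\sqrt{\lambda_j}\in[\sqrt\lambda,\sqrt\lambda+1]}\frac1{1+S_\beta(u_j)}\le C\lambda^{1/4}(\log\lambda)^2 .$$
If $N_\beta(u_j)\le R$, then $1+S_\beta(u_j)\le(4\mathfrak g+5)R$ by Lemma \ref{TOP}. This proves the first assertion. The second follows by taking $R=\lambda^{1/4-\delta}$ and summing over the $O(\sqrt\lambda)$ unit windows below $\sqrt\lambda$. \qed

\end{document}
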